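\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\cc}{{\mathbb C}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\Gm}{{\mathbb G}_{\rm m}}
\newcommand{\srB}{{\mathscr B}}
\newcommand{\srC}{{\mathscr C}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\bc}{{\bf c}}
\newcommand{\PEnd}{{\rm PEnd}}
\newcommand{\SEnd}{{\rm SEnd}}

\title[Topological types of parabolic moduli spaces]{The topological types of parabolic Higgs moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
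Fix a punctured curve and a system of flag multiplicities, with greatest common divisor $m$. We show that the diffeomorphism type of the moduli space of parabolic Higgs bundles of degree $d$ is independent of the generic weights in every rank, as Boden and Yokogawa conjectured, and depends only on $\pm d$ modulo $m$. Conversely, in genus at least two, and in lower genus with enough punctures, the homeomorphism type determines $\pm d$ modulo $m$. In this range we obtain the classification of the generic character varieties with given multiplicities, up to homeomorphism and up to diffeomorphism.
\end{abstract}

\maketitle

\section{Introduction}

The topology of a moduli space of parabolic bundles changes when the weights cross a wall. Boden and Yokogawa \cite{BY} found that the Betti numbers no longer change, in rank two, once a Higgs field is added. They conjectured that in every rank the manifold itself is independent of the generic weights. The degree is a second parameter which the Betti numbers fail to detect. For a compact curve, Hausel asked whether it affects the homeomorphism type \cite[Problem 3.12]{Hausel}.

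For a character variety of a punctured curve, both are questions about the dependence of the topology on the eigenvalues of the local monodromy. Our purpose is to determine this dependence. We first recall the two kinds of moduli spaces and describe the invariant to be used. The results are stated in \S\ref{secresults}.

\subsection{Parabolic Higgs bundles}

Let $Y$ be a compact Riemann surface of genus $g$, let $D\subset Y$ consist of $k\geq 1$ points, and choose $x\in X:=Y-D$. A {\em type} is an array of integers $\beta=(\beta_{y,j})$, with $y\in D$ and $1\leq j\leq \ell_y$, such that $r(\beta):=\sum_j\beta_{y,j}$ is independent of $y$. We fix a type $\mu$ with positive entries and put
$$
n:=r(\mu),\qquad m:=\gcd_{y,j}\mu_{y,j},\qquad \mu_y^{\max}:=\max_j\mu_{y,j}.
$$
A {\em proper subtype} is a type $\beta\neq 0,\mu$ with $0\leq\beta_{y,j}\leq\mu_{y,j}$. A dot denotes the sum of the products of corresponding entries of two arrays.

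A quasi-parabolic bundle of type $\mu$ is a vector bundle $E$ on $Y$ with a decreasing flag in each $E_y$, $y\in D$, whose graded pieces have dimensions $\mu_{y,j}$. Weights $0\leq a_{y,1}<\cdots<a_{y,\ell_y}<1$ define the parabolic degree $\deg E+a\cdot\mu$, and hence stability. They are {\em generic} for the degree $d$ if
$$
\frac{b+a\cdot\beta}{r(\beta)}\neq\frac{d+a\cdot\mu}{n}
$$
for all proper subtypes $\beta$ and all $b\in\zz$. Generic weights exist exactly when $\gcd(d,m)=1$.

For such weights, let $M_{\rm Dol}(a,d)$ be the moduli space of stable parabolic Higgs bundles of degree $d$, with residues acting by zero on the graded pieces. It is smooth. Fixing the determinant and requiring the Higgs field to be trace-free gives $M^0_{\rm Dol}(a,d)$, the space in the conjecture of \cite{BY}.

Nakajima \cite{Nakajima} proved the conjecture in rank two. In higher rank, the invariance of the Betti numbers follows from Thaddeus' description of wall-crossing \cite{Thaddeus,GGM}. Dimakis, Fredrickson and Yae \cite{DFY} have recently assembled these spaces into smooth families over the weights and residues, in order to study their hyperk\"ahler periods.

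\subsection{Character varieties}
\label{secchar}

An array of complex numbers $\xi=(\xi_{y,j})$ is a {\em generic system of exponents of degree $d\in\zz$} if
\begin{equation}
\label{fuchs}
d+\xi\cdot\mu=0,
\end{equation}
if $\xi\cdot\beta\notin\zz$ for all proper subtypes $\beta$, and if $\xi_{y,j}-\xi_{y,j'}\notin\zz$ for $j\neq j'$. These conditions force $\gcd(d,m)=1$. Conversely, for such a $d$ they remove only a locally finite family of hyperplanes from the affine space \eqref{fuchs}. Indeed, $\xi\cdot\beta$ is constant there only for $\beta=(i/m)\mu$ with $0<i<m$, and its value is then $-id/m\notin\zz$.

Let $M_B(\xi)$ be the moduli space of local systems on $X$ whose monodromy at $y$ is semisimple, with eigenvalues $\exp(-2\pi i\xi_{y,j})$ of multiplicities $\mu_{y,j}$. These are the generic character varieties of Hausel, Letellier and Rodriguez-Villegas \cite{HLRV}. They are smooth and affine. The eigenvalues determine $d$ modulo $m$, and we call this class the {\em degree} of the character variety. The fibers of the determinant map $M_B(\xi)\to(\cc^*)^{2g}$ are mutually isomorphic, and we denote one of them by $M_B^0(\xi)$.

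When the eigenvalues are roots of unity, a Galois automorphism multiplies the degree by its cyclotomic character. So all degrees occur in one Galois orbit, and $\ell$-adic cohomology cannot separate them. For scalar local monodromy, which is the case of a compact curve, the cohomology rings in different degrees are isomorphic compatibly with tautological classes and perverse filtrations \cite{dCMSZ}. In that case Shen and Zhang \cite{SZ} have recently proposed a method for distinguishing homotopy types. They obtained the first example of a pair which is not homotopy equivalent, answering Hausel's question negatively.

\subsection{A lattice in degree four}
\label{seclattice}

Let $\Lambda$ be the lattice of pairs $(\beta,b)$ consisting of a type and an integer. It contains
$$
v:=(\mu,d),\qquad e:=(0,1).
$$
The class of $d$ modulo $m$ is characterized by $v-de\in m\Lambda$. Thus $\Lambda$, together with the two lines spanned by $v$ and $e$, determines $\pm d$ modulo $m$.

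We will identify $\Lambda$ with the group of spherical classes in the fourth rational homology of the moduli space. The two lines will then be recovered from the cup product and the Pontryagin classes. The idea of finding a lattice of numerical classes in degree four comes from Markman's work on moduli of sheaves on K3 surfaces \cite{Markman}.

The flags cause the main difficulty. They contribute additional classes to $H^2$, and a homeomorphism need not preserve either these classes or the line spanned by the symplectic class. We deal with this by using all the character varieties which share one underlying manifold. Each carries its own mixed Hodge structure, and their symplectic classes span a dense set of lines.

\subsection{The classification}
\label{secresults}

\begin{theorem}
\label{maindiff}
Fix $(Y,D,\mu)$ and an integer $d$ prime to $m$. As $d'$ runs over the integers congruent to $\pm d$ modulo $m$, and $a$ and $\xi$ run over the generic weights and exponents for $d'$, all the manifolds
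$$
M_{\rm Dol}(a,d'),\qquad M_B(\xi)
$$
are diffeomorphic to one another. The same holds for $M^0_{\rm Dol}(a,d')$ and $M_B^0(\xi)$.
\end{theorem}

This contains the Boden--Yokogawa conjecture. The proof is short and its tools are known. It uses Simpson's degeneration of connections to Higgs bundles \cite{hfnac}, which was applied to compact curves by Hausel and Thaddeus \cite{HT} and to the cohomology of parabolic moduli spaces by Komyo \cite{Komyo}.

Write $M_d$ for the manifold underlying $M_{\rm Dol}(a,d)$. Our main result is the converse of Theorem \ref{maindiff}, under the following assumption.

\begin{hypothesis}
\label{h}
We have $\sum_{y\in D}(n-\mu_y^{\max})\geq(4-2g)n$.
\end{hypothesis}

This is automatic for $g\geq 2$. For $g=0,1$ it holds when there are enough nontrivial flags. For example, flags of type $(m,m)$ suffice at eight points of the sphere or at four points of a torus.

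\begin{theorem}
\label{maintop}
Assume Hypothesis \ref{h}, and let $d,d'$ be prime to $m$. The following are equivalent:
\begin{enumerate}
\item $M_d$ and $M_{d'}$ are homeomorphic;
\item $M_d$ and $M_{d'}$ are diffeomorphic;
\item $d'\equiv\pm d$ modulo $m$.
\end{enumerate}
Consequently, the homeomorphism types of generic character varieties of $X$ with multiplicities $\mu$ are in bijection with $(\zz/m)^{\times}/\{\pm1\}$.
\end{theorem}

Some hypothesis is necessary: for $g=1$ and scalar local monodromy, the character variety is $(\cc^*)^2$ in every degree. We do not settle the converse in the cases of genus zero and one excluded by Hypothesis \ref{h}. Nor do we classify homotopy types, since the proof uses the topological invariance of rational Pontryagin classes.

\section{Logarithmic connections}

\subsection{The Hodge moduli space}

Fix generic weights $a$ and generic exponents $\xi$ for the same degree $d$. For a quasi-parabolic bundle $E$, let $\PEnd(E)$ be the sheaf of endomorphisms preserving the flags. Let $\SEnd(E)$ be the subsheaf acting by zero on their graded pieces. Consider triples $(\lambda,E,\nabla)$, where $E$ has type $\mu$ and degree $d$, and
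$$
\nabla:E\to E\otimes\Omega^1_Y(\log D)
$$
is a $\lambda$-connection. We require its residue at $y$ to preserve the flag and to act by $\lambda\xi_{y,j}$ on the $j$-th graded piece.

The stable triples have a quasi-projective moduli space
$$
\lambda:M_{\rm Hod}\to\cc;
$$
see \cite[\S 5]{IIS} and \cite{Komyo,Alfaya}. Rescaling $\nabla$ gives a $\Gm$-action. The fiber over $0$ is $M_{\rm Dol}(a,d)$.

For $\lambda=1$, an invariant subbundle of type $\beta$ has degree $-\xi\cdot\beta$. Genericity therefore makes every connection irreducible. Hence the fiber $M_{\rm dR}(\xi)$ over $1$ does not depend on $a$.

There is a universal family on $Y\times M_{\rm Hod}$. Indeed, scalars act with weights $\mu_{y,j}$ on the determinants of the graded pieces, and with weight $d+n(1-g)$ on the determinant of cohomology. These integers have no common factor.

The morphism $\lambda$ is smooth. Its obstructions lie in ${\mathbb H}^2$ of the complex
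$$
\PEnd(E)\stackrel{\nabla}{\longrightarrow}\SEnd(E)\otimes\Omega^1_Y(\log D).
$$
By Serre duality this group is dual to the endomorphisms of $(E,\nabla)$, which are scalars. Thus the trace-free part vanishes. The trace is the obstruction for the determinant. It is zero because, by \eqref{fuchs}, the corresponding space in rank one is an affine bundle over ${\rm Pic}^d(Y)\times\cc$.

\begin{lemma}
\label{limits}
Every point of $M_{\rm Hod}$ has a limit under the $\Gm$-action as $t\to0$, and the fixed locus is compact.
\end{lemma}
\begin{proof}
The fixed points lie over $\lambda=0$. On that fiber both assertions follow from the properness of the parabolic Hitchin map \cite{Yokogawa}.

For $\lambda=1$ we use the destabilizing modifications of \cite{idm}. Give all subquotients of $E$ their induced flags, and put
$$
w(F):={\rm pardeg}\,F-\frac{{\rm rk}\,F}{n}\,{\rm pardeg}\,E.
$$
Consider the finite decreasing filtrations by subbundles such that $\nabla F^i\subset F^{i-1}\otimes\Omega^1_Y(\log D)$. By irreducibility, their proper nonzero terms are distinct, so there are at most $n-1$ of these terms. The numbers $\sum_iw(F^i)$ are therefore bounded above, and they lie in finitely many cosets of $\zz$. Choose a filtration attaining the maximum.

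Suppose that the associated graded Higgs bundle is not semistable. Its maximal destabilizing subbundle $H$ is graded, by uniqueness. Define $F^i\subset G^i\subset F^{i-1}$ by $G^i/F^i=H^{i-1}$. Since $H$ is invariant, $G^\bullet$ is again a filtration of the kind considered. But
$$
\sum_i w(G^i)=\sum_i w(F^i)+w(H)>\sum_i w(F^i),
$$
a contradiction. So the graded Higgs bundle is semistable, and hence stable. The Rees construction exhibits it as the required limit.
\end{proof}

\begin{proposition}
\label{trivial}
The map $\lambda:M_{\rm Hod}\to\cc$ is a trivial $C^\infty$ fiber bundle.
\end{proposition}
\begin{proof}
Let $K\subset M_{\rm Hod}$ be the set of points having a limit as $t\to\infty$. Let $\Gm$ act on $M_{\rm Hod}\times\cc$, with weight one on the second factor. In view of Lemma \ref{limits}, Simpson's quotient theorem \cite[\S 11]{hfnac} says that the complement of $K\times\{0\}$ is open and has a separated, complete geometric quotient. The stabilizers there are finite, so the action is proper and cocompact. Consequently
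$$
\overline{M}:=\bigl((M_{\rm Hod}\times\rr_{\geq0})-(K\times\{0\})\bigr)/\rr_{>0}
$$
is a compact manifold with boundary.

Consider the closed subset
$$
\{([p,s],\tau)\in\overline{M}\times\cc:\lambda(p)=s\tau\}.
$$
Since $\lambda$ is a submersion, this is a manifold with boundary, and $\tau$ is a submersion both on it and on its boundary. The map $\tau$ is proper, so Ehresmann's theorem trivializes it over $\cc$. Setting $s=1$ identifies the interior with $M_{\rm Hod}$, and $\tau$ with $\lambda$.
\end{proof}

\subsection{Riemann--Hilbert and Hecke operations}

The residues of a connection in $M_{\rm dR}(\xi)$ are semisimple and nonresonant, and their eigenspaces determine the flags. Deligne's theorem on logarithmic extensions \cite{Deligne} therefore makes the monodromy map
$$
M_{\rm dR}(\xi)\longrightarrow M_B(\xi)
$$
a holomorphic bijection. Both sides are manifolds, so it is a biholomorphism. Proposition \ref{trivial} now gives a diffeomorphism
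\begin{equation}
\label{ident}
M_{\rm Dol}(a,d)\cong M_B(\xi)
\end{equation}
for every generic $a$ and every generic $\xi$ of degree $d$.

Adding $1$ to a single exponent $\xi_{y,j}$ leaves $M_B(\xi)$ unchanged and replaces $d$ by $d-\mu_{y,j}$. On connections, this is a Hecke operation along an eigenspace of the residue; compare the Hecke-gauge groupoid of \cite{twistor}. These operations and their inverses change $d$ by any multiple of $m$. Complex conjugation of local systems gives a diffeomorphism $M_B(\xi)\cong M_B(-\overline{\xi})$, and replaces $d$ by $-d$.

To treat a fixed determinant $L$, choose a logarithmic connection $\nabla_L$ on $L$ with residues $\sum_j\mu_{y,j}\xi_{y,j}$. Take the closed $\Gm$-invariant subvariety of $M_{\rm Hod}$ where the determinant is $(L,\lambda\nabla_L)$. It is smooth over $\cc$ because the trace-free obstructions vanish. Its fibers over $0$ and $1$ are $M^0_{\rm Dol}(a,d)$ and a copy of $M^0_B(\xi)$, and the same arguments apply.

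This proves Theorem \ref{maindiff}.

\section{Comparison with the stack of bundles}

In Theorem \ref{maintop}, only the implication (1)$\Rightarrow$(3) remains. Condition (3) is automatic when $m\leq4$. From now on we assume Hypothesis \ref{h} and $m\geq5$.

\subsection{Bundles with extra endomorphisms}

For types $\beta,\gamma$, set
$$
(\beta,\gamma):=(2g-2+k)\,r(\beta)r(\gamma)-\beta\cdot\gamma,\qquad
\Delta(\beta):=\tfrac12(\beta,\beta).
$$
Riemann--Roch gives $\chi(\PEnd(E))=-\Delta(\beta)$ for $E$ of type $\beta$. Hypothesis \ref{h} can be written as
\begin{equation}
\label{eta}
\eta:=(2g-2+k)n-\sum_y\mu_y^{\max}\geq2n.
\end{equation}
Put $\Delta:=\Delta(\mu)$ and $N:=\Delta+1-g$. We have both $(\mu,\mu)\geq\eta n$ and $(\mu,\mu)\geq(2g-2)n^2$. It follows that
\begin{equation}
\label{large}
(\mu,\mu)>0,\qquad N\geq n^2-1.
\end{equation}

Let $\srB$ be the stack of quasi-parabolic bundles of type $\mu$ and degree $d$. It is smooth and connected, of dimension $\Delta$. The following dimension count is of the kind introduced by Laumon \cite{Laumon}; see also \cite{Soibelman} for parabolic bundles on the projective line.

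\begin{lemma}
\label{pairs}
The pairs $(E,f)$, with $E\in\srB$ and $f\in H^0(\PEnd(E))$ nonscalar, form a stack of dimension at most $\Delta-n$.
\end{lemma}
\begin{proof}
The eigenvalues of $f$ are constant. Order them, and filter each generalized eigenbundle by the kernels of the powers of the nilpotent part of $f$. This gives a filtration of $E$ by subbundles, with nonzero quotients $E_1,\ldots,E_s$ on which $f$ is scalar. We have $s\geq2$. Let $\beta_i$ and $r_i$ be the type and rank of $E_i$.

Fix the types, the degrees and the $s$ scalars. Let ${\mathfrak p}\subset\PEnd(E)$ consist of the endomorphisms preserving the filtration. Let ${\mathfrak n}\subset{\mathfrak p}$ consist of those inducing zero on all the $E_i$. The filtration and a parabolic flag can be split simultaneously, so ${\mathfrak p}/{\mathfrak n}=\bigoplus\PEnd(E_i)$. The deformation complex of the filtered pair is
$$
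[f,\cdot\,]:{\mathfrak p}\longrightarrow{\mathfrak n}.
$$
At the generic point of $Y$, the centralizer of $f$ preserves the filtration and has dimension $\sum r_i^2$. Thus the differential is generically onto, and ${\mathbb H}^2=0$. The stack of these filtered pairs has dimension at most
$$
\dim{\mathbb H}^1-\dim{\mathbb H}^0=-\chi({\mathfrak p}/{\mathfrak n})=\sum_i\Delta(\beta_i).
$$
Allowing the scalars to vary adds at most $s$.

For a proper subtype $\beta$ of rank $r$, put $t_{y,j}=\beta_{y,j}/\mu_{y,j}$. The concavity of $t(1-t)$ gives
$$
\sum_j\beta_{y,j}(\mu_{y,j}-\beta_{y,j})
\leq\mu_y^{\max}\sum_j\mu_{y,j}t_{y,j}(1-t_{y,j})
\leq\mu_y^{\max}\,\frac{r(n-r)}{n}.
$$
By \eqref{eta}, therefore, $(\beta,\mu-\beta)\geq2r(n-r)\geq2(n-1)$. Hence
$$
\Delta-\sum_i\Delta(\beta_i)=\tfrac12\sum_i(\beta_i,\mu-\beta_i)\geq s(n-1).
$$
Each of our countably many families has dimension at most $\Delta-s(n-2)\leq\Delta-n$.
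\end{proof}

Let $\srC$ be the stack of connections with generic exponents $\xi$ of degree $d$. A universal family identifies it with $M_{\rm dR}(\xi)\times B\Gm$. The variety $M_B(\xi)$ has pure dimension $2\Delta+2$ by \cite{HLRV}, so $\srC$ is smooth of pure dimension $2\Delta+1$.

\begin{proposition}
\label{compare}
The forgetful map $\srC\to\srB$ induces isomorphisms on homotopy groups and on cohomology in degrees at most $2n$.
\end{proposition}
\begin{proof}
Let $\srB_h$ be the locus where $h^0(\PEnd(E))=h$. For $h\geq2$, Lemma \ref{pairs} gives $\dim\srB_h\leq\Delta-n-h$. The connections on a given $E\in\srB_h$, if there are any, form an affine space under
$$
H^0\bigl(\SEnd(E)\otimes\Omega^1_Y(\log D)\bigr)=H^1(\PEnd(E))^*,
$$
which has dimension $\Delta+h$. The inverse image of $\srB_h$ thus has dimension at most $2\Delta-n$. So the complement of $\srB_1$, and its inverse image in $\srC$, both have complex codimension at least $n+1$. Removing them does not affect homotopy or cohomology through degree $2n$.

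For $E\in\srB_1$, the obstruction to the existence of a connection lies in $H^0(\PEnd(E))^*=\cc$. As in Weil's criterion (see \cite{CB}), its value on the identity is, up to sign, $d+\xi\cdot\mu=0$. Therefore $\srC\to\srB$ is an affine bundle over $\srB_1$.
\end{proof}

\subsection{Tautological classes and spheres}

Put $M:=M_d$, and define the graded ring
$$
A:=H^*(M,\qq)\big/\bigl(H^1(M,\qq)\bigr).
$$
It is functorial for homeomorphisms. Let $U$ be a universal bundle on $Y\times M$. Write $U_x$ for its restriction to $\{x\}\times M$, and $U_{y,j}$ for the graded pieces of the universal flags. We normalize the Chern characters of all these bundles by
$$
\widehat{\ch}(V):=\ch(V)\exp\bigl(-c_1(U_x)/n\bigr).
$$
The resulting classes do not depend on the choice of $U$. They are respected by the identifications \eqref{ident}, since $U$ extends over $M_{\rm Hod}$. Set
$$
\bc_q:=\Bigl(\bigl(\widehat{\ch}_q(U_{y,j})\bigr)_{y,j},\ \int_Y\widehat{\ch}_{q+1}(U)\Bigr)\in\Lambda\otimes A^{2q}.
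$$
Let $v^\perp\subset\Lambda_\qq^*$ be the annihilator of $v$, and put $\theta_u:=u(\bc_1)\in A^2$ for $u\in v^\perp$.

\begin{corollary}
\label{taut}
\
\begin{enumerate}
\item In degrees at most $2n$, the ring $A$ is generated by the coordinates of the $\bc_q$ and by the classes $\int_\gamma\widehat{\ch}_q(U)$, with $\gamma\in H_1(Y)$ and $q\geq2$.
\item The map $u\mapsto\theta_u$ is an isomorphism $v^\perp\cong A^2$.
\item Evaluation of $\bc_2$ identifies the image of $\pi_4(M)\to H_4(M,\qq)$ with $\Lambda$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Atiyah and Bott \cite{AB}, the homotopy type of the stack of vector bundles classifies topological families of bundles on $Y$. Its rational cohomology is generated by the K\"unneth components of the universal Chern classes. The stack $\srB$ is a fiber product of flag bundles over it. Hence $\srB$ classifies topological families with flags, and the classes of the graded pieces complete a set of generators.

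Apply Proposition \ref{compare}. The cohomology of $M\times B\Gm$ is a polynomial ring over that of $M$, and we may take as its variable the first Chern class of the universal bundle at $x$. Setting this variable equal to zero shows that the normalized classes generate through degree $2n$. This gives (1).

Let $q\in\{1,2\}$ and $(\beta,b)\in\Lambda$. Let $\kappa\in\widetilde K(S^{2q})$ be the Bott generator, with $\int\ch_q(\kappa)=1$. Take a bundle $E_0$ of rank $n$ and degree $d$ on $Y$. The class
$$
[E_0]\boxtimes1+\bigl(r(\beta)+b[{\rm pt}]\bigr)\boxtimes\kappa\in K(Y\times S^{2q})
$$
is represented by a bundle of rank $n$. Its restriction to $\{y\}\times S^{2q}$ is a direct sum of bundles with classes $\mu_{y,j}+\beta_{y,j}\kappa$. Both assertions hold because all the ranks are at least five, which is in the stable range.

By Proposition \ref{compare}, this family comes from a map $S^{2q}\to M$, up to tensoring with a line bundle on the sphere. For $q=2$, the value of $\bc_2$ on it is $(\beta,b)$. For $q=1$, the value of $\bc_1$ is $(\beta,b)-\frac{r(\beta)}{n}v$.

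The case $q=1$ gives injectivity in (2). Surjectivity follows from (1), since $r(\bc_1)=0$ and $\Lambda_\qq^*=\qq r\oplus v^\perp$.

Finally, $\bc_2$ has integral values on every $4$-sphere, by Bott periodicity and the K\"unneth formula for $K(Y\times S^4)$. We have just realized all of $\Lambda$. Products of classes of positive degree vanish on a sphere, so (1) shows that the value of $\bc_2$ determines its rational homology class. This proves (3).
\end{proof}

Evaluation on spheres thus defines a linear map
$$
\rho:A^4\to\Lambda_\qq^*.
$$
It kills products of classes of positive degree, and $\rho(u(\bc_2))=u$.

\section{Tangent bundles and cohomology}

\subsection{Pontryagin classes}

The variety $M_B(\xi)$ is the quotient, by a free action of $PGL_n$, of a regular fiber of a map
$$
GL_n^{2g}\times\prod_yC_y\longrightarrow SL_n,
$$
where the $C_y$ are the conjugacy classes \cite{HLRV}. The eigenbundles of the local monodromy are topologically the $U_{y,j}$. Consequently, in topological $K$-theory,
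\begin{equation}
\label{tangent}
T:=TM_B(\xi)=2+(2g-2+k)\,{\rm End}(U_x)-\sum_{y,j}{\rm End}(U_{y,j}).
\end{equation}
The classes $\ch_s(T)$ vanish for odd $s$. For even $s$, they are universal polynomials in the Pontryagin classes of $M$. By Novikov's theorem \cite{Novikov}, a homeomorphism $M_d\to M_{d'}$ therefore preserves every $\ch_s(T)$.

Modulo products, $\ch_2({\rm End}\,V)=2\,{\rm rk}(V)\,\ch_2(V)$. Hence
\begin{equation}
\label{pone}
\rho(\ch_2(T)):(\beta,b)\longmapsto2(\mu,\beta).
\end{equation}

\subsection{Varying the mixed Hodge structure}

Suppose that $\xi$ is generic and rational. By \eqref{ident}, the variety $M_B(\xi)$ puts a mixed Hodge structure on $A$. We use Deligne's splitting $I^{p,q}$, which is compatible with products. Let $A^{i,w}$ be the summand $I^{w,w}$ of $A^i\otimes\cc$; it depends on $\xi$. Define
$$
u_\xi(\beta,b):=b+\xi\cdot\beta.
$$
Then $u_\xi\in v^\perp$ and $u_\xi(e)=1$. By \S\ref{secchar}, these functionals fill the complement of a locally finite family of hyperplanes in the rational affine space
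\begin{equation}
\label{affine}
\{u\in v^\perp:u(e)=1\}.
\end{equation}

\begin{lemma}
\label{weights}
For the mixed Hodge structure defined by $\xi$, we have
$$
\widehat{\ch}_q(U_{y,j})\in A^{2q,q},\quad
\int_\gamma\widehat{\ch}_q(U)\in A^{2q-1,q},\quad
u_\xi(\bc_q)\in A^{2q,q+1}.
$$
\end{lemma}
\begin{proof}
The eigenspaces of the monodromy at $y$ define an algebraic principal bundle on $M_B(\xi)$, with group $(\prod_jGL_{\mu_{y,j}})/\Gm$. The first classes are characteristic classes of this bundle, so they have type $(q,q)$.

For the others we use Shende's theorem \cite{Shende}. On the stack of $G$-local systems on a compact surface, it says that all K\"unneth components of a universal characteristic class of degree $2q$ have Hodge type $(q,q)$.

Choose a large common denominator $b_0$ of the exponents. By \eqref{eta}, the orbifold obtained from $Y$ by giving order $b_0$ to the points of $D$ is hyperbolic. So there is a finite Galois cover $p:Z\to Y$, ramified to order exactly $b_0$ over $D$ and unramified elsewhere. The pulled back local systems extend over $Z$. This gives an algebraic morphism from $M_B(\xi)$ to the stack of $PGL_n$-local systems on $Z$.

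Let $\widetilde U$ be the corresponding family of bundles with nonsingular connection, over $M_{\rm dR}(\xi)$. At a point $z$ over $y$, it is obtained from $p^*U$ by twisting the $j$-th eigendirection by ${\mathcal O}(b_0\xi_{y,j}z)$. Therefore
$$
\ch(\widetilde U)=p^*\ch(U)+\sum_{y,j}\ \sum_{p(z)=y}b_0\,\xi_{y,j}\,[z]\,\ch(U_{y,j}).
$$
There are $\deg(p)/b_0$ points over each $y$, so
$$
\int_Z\widehat{\ch}_{q+1}(\widetilde U)=\deg(p)\,u_\xi(\bc_q),\qquad
\int_{\gamma'}\widehat{\ch}_q(\widetilde U)=\int_{p_*\gamma'}\widehat{\ch}_q(U).
$$
The bundle $\widetilde U$ has degree zero on $Z$. Thus $c_1(\widetilde U)=c_1(U_x)$ modulo the ideal generated by $H^1(M)$. Modulo this ideal, $\widehat{\ch}(\widetilde U)$ is the characteristic class $\ch(\widetilde U)\exp(-c_1(\widetilde U)/n)$ of the projective bundle. Since $p_*$ is onto in rational homology, Shende's theorem gives the remaining assertions.
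\end{proof}

Write $\theta:=\theta_{u_\xi}$, and let $P\subset\Lambda_\qq$ be the plane spanned by $(\mu,0)$ and $e$. It contains $v$ and is independent of $d$. Corollary \ref{taut} and Lemma \ref{weights} give
\begin{equation}
\label{degtwo}
A^2\otimes\cc=A^{2,1}\oplus A^{2,2},\qquad
A^{2,1}=P^\perp\otimes\cc,\qquad A^{2,2}=\cc\theta.
\end{equation}

\begin{lemma}
\label{lefschetz}
For $0\leq l\leq N$, multiplication by $\theta^l$ is an isomorphism
$$
A^{i,N-l}\longrightarrow A^{i+2l,N+l}.
$$
In particular $\theta^N\neq0$.
\end{lemma}
\begin{proof}
The complex dimension of $M_B(\xi)$ is $2N_1$, where $N_1=N+g$. Mellit's curious Lefschetz theorem for generic character varieties \cite{Mellit} gives a class $\omega\in H^2(M,\cc)$ such that all the maps
$$
\omega^l:{\rm Gr}^W_{2N_1-2l}H^i(M)\longrightarrow{\rm Gr}^W_{2N_1+2l}H^{i+2l}(M)
$$
are isomorphisms. Since $H^2(M)$ is of Hodge--Tate type, we may replace $\omega$ by its component of type $(2,2)$.

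Put $S=(\cc^*)^{2g}$, and let $\Gamma$ be its $n$-torsion subgroup. Tensor product identifies $M_B(\xi)$ with $(S\times M_B^0(\xi))/\Gamma$. So
$$
H^*(M)=H^*(S)\otimes H^*(M_B^0(\xi))^\Gamma
$$
as rings with mixed Hodge structure. The generators used in the proof of Corollary \ref{taut} show that $\dim H^1(M)\leq2g$. The second factor thus vanishes in degree one, and is isomorphic to $A$. By \eqref{degtwo}, we have $\omega=\omega_S+c\theta$ with $\omega_S\in H^2(S)$ and $c\in\cc$.

Keep the components of type $(w,w)$, and grade them by $w$. Decompose the two factors into homogeneous Jordan strings for $\omega_S$ and $c\theta$. The tensor product of strings centered at $w_1$ and $w_2$ is a sum of strings centered at $w_1+w_2$. By Mellit's theorem, all the strings in the product are centered at $N_1$. Hence the strings of each factor have a common center. For $H^*(S)$, the symmetry of the Betti numbers shows that this center is $g$. For $A$ it is therefore $N$, which is the assertion.
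\end{proof}

The next lemma recovers the line through $u_\xi$ in $\Lambda_\qq^*$ from the class $\theta$ and the cup product.

\begin{lemma}
\label{kernel}
We have $\rho\bigl(\ker(\theta^{N-2}:A^4\to A^{2N})\bigr)=\qq u_\xi$.
\end{lemma}
\begin{proof}
We may extend scalars to $\cc$. By Corollary \ref{taut} and Lemma \ref{weights},
$$
A^4\otimes\cc=A^{4,2}\oplus A^{4,3}\oplus A^{4,4},
$$
and the last two summands are spanned by $u_\xi(\bc_2)$ and products of classes of degree two. The kernel respects this decomposition. By Lemma \ref{lefschetz}, it meets $A^{4,2}$ trivially. Its image under $\rho$ is thus contained in $\cc u_\xi$.

Conversely, Lemma \ref{lefschetz} gives
$$
\theta^{N-2}u_\xi(\bc_2)\in A^{2N,2N-1}=\theta^{N-1}A^{2,1}.
$$
So $u_\xi(\bc_2)-\theta\alpha$ lies in the kernel for some $\alpha\in A^{2,1}$. Its image under $\rho$ is $u_\xi$.
\end{proof}

\subsection{The classes of the flags}

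Let $\varphi:M_d\to M_{d'}$ be a homeomorphism. We mark the objects attached to $M_{d'}$ with a prime. By Corollary \ref{taut}, the maps $\varphi_*$ on spherical classes and $\varphi^*$ in degree two give isomorphisms
$$
\Phi:\Lambda\to\Lambda,\qquad\Psi:v'^\perp\to v^\perp.
$$

\begin{proposition}
\label{flags}
We have $\Psi(P^\perp)=P^\perp$.
\end{proposition}
\begin{proof}
Fix rational generic exponents of degree $d$. The weights of $A^i$ are at most $2i$, so $\bigoplus_iW_{2i-1}A^i$ is an ideal. Let $R$ be the quotient ring, with complex coefficients. By Lemma \ref{weights}, all the tautological generators other than $\theta$ vanish in $R$, and so do the classes $\ch_s(T)$ for $s>0$. In particular, $R$ is generated by $\theta$ through degree $2n$. On the other hand, $\theta^s$ is nonzero in $R$ for $s\leq N$, by Lemma \ref{lefschetz}.

Consider the composite $\psi:A'\stackrel{\varphi^*}{\longrightarrow}A\to R$. The normalized Chern classes of $U'_x$ and $U'_{y,j}$ have degree at most $2n$. Their images are therefore scalar multiples of powers of $\theta$. Write the image of the total normalized Chern class of $U'_x$ as
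$$
\prod_{i=1}^n(1+z_i\theta),\qquad z_i\in\cc,\qquad\sum_iz_i=0.
$$
Since $\theta^n\neq0$, the Whitney formula at $y$ is an identity of polynomials. It partitions $\{1,\ldots,n\}$ into sets $I_{y,j}$ of sizes $\mu_{y,j}$, such that the $z_i\theta$ with $i\in I_{y,j}$ are the Chern roots corresponding to $U'_{y,j}$.

Let $\delta_z$ be the unit mass at $z$, and define a signed measure on $\cc$ by
$$
\nu:=(2g-2+k)\sum_{i,i'}\delta_{z_i-z_{i'}}-\sum_{y,j}\ \sum_{i,i'\in I_{y,j}}\delta_{z_i-z_{i'}}.
$$
By \eqref{tangent} and Novikov's theorem, for $s>0$ we have
$$
\frac{\theta^s}{s!}\int z^s\,d\nu=\psi(\ch_s(T'))=\ch_s(T)=0\quad\mbox{in }R.
$$
Thus the moments of $\nu$ of orders $1,\ldots,N$ vanish. The support of $\nu$ contains at most $n(n-1)$ nonzero points, and $n(n-1)\leq N$ by \eqref{large}. The Vandermonde determinant shows that $\nu$ is supported at $0$.

For any set of indices $I$,
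$$
\sum_{i,i'\in I}|z_i-z_{i'}|^2=2|I|\sum_{i\in I}|z_i|^2-2\Bigl|\sum_{i\in I}z_i\Bigr|^2.
$$
Using this and $\sum z_i=0$, we obtain
$$
0=\int|z|^2\,d\nu\geq2\eta\sum_i|z_i|^2.
$$
So all the $z_i$ vanish, and $\psi$ kills every $\widehat{\ch}_1(U'_{y,j})$. These classes span $P^\perp\subset A'^2$. By \eqref{degtwo}, the kernel of $A^2\to R$ is also $P^\perp$. Hence $\Psi(P^\perp)\subset P^\perp$, and equality follows because $\Psi$ is injective.
\end{proof}

\subsection{Recovering the degree}

\begin{proposition}
\label{lines}
We have $\Phi(v)=\pm v'$ and $\Phi(e)=\pm e$.
\end{proposition}
\begin{proof}
By Proposition \ref{flags}, there is $c\in\qq^*$ such that $c\Psi$ carries the affine space \eqref{affine} for $d'$ onto the one for $d$. Take $u'$ in the first space, outside a locally finite family of hyperplanes. Then $u'=u_{\xi'}$ and $c\Psi(u')=u_\xi$ for rational generic exponents $\xi'$ and $\xi$.

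The isomorphism $\varphi^*$ carries the kernel of $\theta_{u'}^{N-2}$ in $A'^4$ onto the kernel of $\theta_{u_\xi}^{N-2}$ in $A^4$. It also satisfies $\rho\circ\varphi^*=\Phi^*\circ\rho'$. Applying Lemma \ref{kernel} on both sides gives
$$
\Phi^*(u')\in\qq\,\Psi(u').
$$
The multiples of these $u'$ are Zariski dense in $v'^\perp$, and linear dependence is a closed condition. As $\Psi$ is injective, the inclusion holds for every $u'\in v'^\perp$. Consequently
$$
\Phi^*(v'^\perp)=v^\perp,\qquad\Phi^*(P^\perp)=P^\perp.
$$
The vectors $v,v'$ are primitive, so the first equality gives $\Phi(v)=\pm v'$. The second gives $\Phi(P)=P$.

By \eqref{pone}, $\Phi$ also preserves the functional $(\beta,b)\mapsto(\mu,\beta)$. Its kernel on $P$ is $\qq e$, because $(\mu,\mu)>0$. Since $e$ is primitive, $\Phi(e)=\pm e$.
\end{proof}

Now $v-de$ belongs to $m\Lambda$, and so does its image under $\Phi$. By Proposition \ref{lines}, that image is $(\mu,d'\pm d)$ up to an overall sign. Therefore $d'\equiv\pm d$ modulo $m$. This finishes the proof of Theorem \ref{maintop}.

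\end{document}
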